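\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypothesis}[lemma]{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GOE}{\mathsf{GOE}}
\newcommand{\SE}{\mathsf{SE}}
\newcommand{\Risk}{\mathsf{Risk}}
\newcommand{\qA}{q_{\mathrm{AMP}}}
\newcommand{\qB}{q_{\mathrm{Bayes}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
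\newcommand{\sG}{\mathsf{G}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfx}{\mathsf{x}}
\newcommand{\sfy}{\mathsf{y}}
\newcommand{\sfm}{\mathsf{m}}

\title{Optimality of Approximate Message Passing from\\ Worst-Case Hardness in Rank-One Matrix Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of $\theta\theta^{\sT}$ from $Y=\theta\theta^{\sT}/n+W$, where the entries of $\theta\in\RR^n$ are drawn from a bounded prior. When $W$ is Gaussian, it is conjectured that no polynomial-time estimator improves on Bayes approximate message passing (AMP), even where the Bayes risk is much smaller. Sharp lower bounds are known for restricted algorithms, such as low-degree polynomials.

We prove a sharp lower bound for \emph{all} polynomial-time algorithms, from a \emph{worst-case} assumption, when $W$ ranges over the universality class of Gaussian noise. This class consists of the matrices on which every mean-field model with bounded spins has the Gaussian free energy. The Bayes risk remains attainable on the whole class, and so does the AMP risk for priors of nonzero mean. An efficient estimator that surpasses AMP on the class would solve 3SAT in randomized time $2^{N^{0.98}}$. Up to an error of vanishing norm, our hard instances differ from Gaussian ones by a matrix of rank $n^{o(1)}$. The conjecture for exactly Gaussian noise remains open.
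\end{abstract}

\section{Introduction}

In many high-dimensional estimation problems the optimal error can be computed exactly, and every known efficient algorithm falls short of it. Statistical physics makes a precise prediction about these gaps. In a large family of models, the best efficient algorithm should be Bayes approximate message passing (AMP), whose error is given by a scalar fixed point equation \cite{LKZ17,CM22}.

Two kinds of rigorous support are available. Average-case reductions transfer hardness from another random problem \cite{BR13,BBH18,BB20}, but seldom keep track of constants. Lower bounds for restricted algorithms can be sharp, as for first order methods \cite{CMW20,MWu22} and low-degree polynomials \cite{MW22,SW25,Li26,FJSW26}, but say nothing about other algorithms. Worst-case complexity is usually regarded as the wrong tool for such questions. We show that it pins down the AMP error exactly, once the estimator is asked to work for every noise matrix that has the thermodynamics of Gaussian noise.

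We consider symmetric rank-one estimation. A prior $\pi$ supported on $[-M,M]$ is fixed, $\theta\sim\pi^{\otimes n}$, and we observe
\begin{equation}\label{eq:model}
Y=\frac1n\,\theta\theta^{\sT}+W .
\end{equation}
In the \emph{Gaussian model}, $W=Z$ is independent of $\theta$ and $Z\sim\GOE(n)$. That is, $Z$ is symmetric with independent centered Gaussian entries, of variance $1/n$ above the diagonal and $2/n$ on it. The risk of an estimator $\hat X$ is
\[
\Risk(\hat X)=\limsup_{n\to\infty}\frac1{n^2}\E\|\hat X(Y)-\theta\theta^{\sT}\|_F^2 .
\]

Let us recall what is known in the Gaussian model. For $(\Theta,G)\sim\pi\otimes\mathcal N(0,1)$ put $\rho=\E\Theta^2$ and
\[
\SE(q)=\E\big\{\E[\Theta\mid q\Theta+\sqrt q\,G]^2\big\},\qquad
\Psi(q)=\frac{q^2}4-\frac{\rho q}2+I(\Theta;\sqrt q\,\Theta+G),
\]
where $I$ is mutual information. The fixed points of $\SE$ are the stationary points of $\Psi$. Define
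\[
\qA=\min\{q\ge0:\ \SE(q)=q,\ \SE'(q)\le1\},\qquad \qB=\arg\min_{q\ge0}\Psi(q).
\]

\begin{theorem}[\cite{LM19,MV21,FJSW26}]\label{thm:earlier}
In the Gaussian model the following hold.
\begin{itemize}
\item[(a)] If $\Psi$ has a unique minimizer, the minimum mean squared error tends to $\rho^2-\qB^2$.
\item[(b)] The risk of Bayes AMP tends to $\rho^2-\qA^2$ as the number of iterations grows. (A spectral initialization is used when $\E\Theta=0$ and $\rho>1$.)
\item[(c)] If $\SE'(\qA)<1$, every polynomial estimator of degree $o(n)$ has risk at least $\rho^2-\qA^2$.
\end{itemize}
\end{theorem}

Part (c) is due to Fu, Jones, Sohn and Wein. The first result of this type was proved by Montanari and Wein \cite{MW22} for constant degree, and Li \cite{Li26} reached degree $o(n^{1/60})$. For sparse priors there is a range of signal strengths in which $\qA<\qB$.

Both $\qA$ and $\qB$ come from free energy calculations. We call the noise \emph{GOE-like} if it has bounded norm and no free energy of bounded spins distinguishes it from $Z$ (Definition~\ref{def:class}). It may depend on $\theta$. We prove the following (Theorem~\ref{thm:main}).
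\begin{itemize}
\item Passing to GOE-like noise costs nothing. The Gaussian posterior mean still has risk $\rho^2-\qB^2$. If $\E\Theta\ne0$, Bayes AMP still has risk $\rho^2-\qA^2$.
\item Assume that 3SAT with $N$ clauses cannot be solved in randomized time $2^{N^{0.98}}$. Then, for every bounded prior and every polynomial-time estimator, some GOE-like noise forces risk at least $\rho^2-\qA^2$.
\end{itemize}
So the predicted statistical-computational gap, with both of its constants, is a theorem about the universality class.

The lower bound starts from two observations. First, after conditioning on the trajectory of AMP, the part of the signal still unknown is a subcritical spike $\xi\xi^{\sT}/n$. Second, subcritical spikes with \emph{Gaussian} entries do not change any free energy. We can therefore hide $\xi$ in a subspace of decoy spikes, provided every other direction of the subspace looks Gaussian to bounded spins. The main work is to build such a subspace from a formula with a unique satisfying assignment. The assignment must give exactly one non-Gaussian direction, with a prescribed law of entries. We achieve this with a probabilistically checkable proof on low-rank matrices.

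Section~\ref{sec:main} gives the definitions and results. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and lower bounds. Technical lemmas are proved in the appendices.

\section{Main results}\label{sec:main}

We write $|\cdot|$ for the Euclidean norm in a fixed dimension, $\|\cdot\|$ for the Euclidean norm in $\RR^n$, and $\mathsf W_1,\mathsf W_2$ for Wasserstein distances. We take $M\ge1$ to be an integer.

\subsection{Background: AMP}

Suppose $\E\Theta\neq0$. Let $q_0=0$ and $q_{s+1}=\SE(q_s)$, so that $q_s\uparrow\qA$. Let $\sfy_s=q_s\Theta+B(q_s)$, where $B$ is a Brownian motion independent of $\Theta$. Put $f_s(y)=\E[\Theta\mid\sfy_s=y]$, with $f_0\equiv\E\Theta$, and $b_s=\E f_s'(\sfy_s)$. Each $f_s$ is bounded and Lipschitz. Bayes AMP starts from $y^0=m^{-1}=0$ and iterates
\begin{equation}\label{eq:amp}
m^s=f_s(y^s),\qquad y^{s+1}=Ym^s-b_sm^{s-1},
\end{equation}
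with $f_s$ applied entrywise. Its estimate after $t$ steps is $m^t(m^t)^{\sT}$.

\begin{theorem}[State evolution \cite{BM11,BMN20,MWu22}]\label{thm:se}
In the Gaussian model, for fixed $t$, the empirical law of $(\theta_i,y^1_i,\dots,y^t_i)_{i\le n}$ converges in $\mathsf W_2$, in probability, to the law of $(\Theta,\sfy_1,\dots,\sfy_t)$.
\end{theorem}

The variables $\sfm_s=f_s(\sfy_s)=\E[\Theta\mid\sfy_0,\dots,\sfy_s]$ form a martingale, and $\E\sfm_s^2=\E\Theta\sfm_s=q_{s+1}$. We also use the identity $\SE'(q_s)=\E[\Var(\Theta\mid\sfy_s)^2]$ from \cite{GWSV11}.

\subsection{Background: GOE-like noise}

Let $p\ge1$ be an integer. A \emph{$p$-test} is a pair $(\nu,\Phi)$. Here $\nu$ is a probability measure on $[-p,p]^p$, and $\Phi$ is a real function of a probability measure on $\RR^{1+2p}$ which is $p$-Lipschitz for $\mathsf W_1$. For $X\in\RR^{n\times p}$, let $\hat\mu(\theta,X,WX)$ be the empirical law of the rows of $[\theta,X,WX]$. The free energy of the test is
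\[
\phi(\theta,W)=\frac1n\log\int\exp\big\{n\,\Phi(\hat\mu(\theta,X,WX))\big\}\,\nu^{\otimes n}(dX).
\]
By adding zero columns to $X$, a $p$-test is a $p'$-test for every $p'\ge p$. Directly from the definition,
\begin{equation}\label{eq:lip}
|\phi(\theta,W)-\phi(\theta',W')|\le\frac{p\|\theta-\theta'\|}{\sqrt n}+\sup_{X\in[-p,p]^{n\times p}}\frac pn\sum_{i\le n}\big|((W-W')X)_i\big|,
\end{equation}
and the last term is at most $p^{5/2}\|W-W'\|_{\op}$. In particular $\phi(\theta,Z)$ concentrates around its mean over $Z$.

\begin{definition}\label{def:class}
A sequence of random pairs $(\theta,W)$, with $\theta\sim\pi^{\otimes n}$ and $W$ symmetric, is \emph{GOE-like} if:
\begin{itemize}
\item[(i)] $\PP(\|W\|_{\op}\le C)\to1$ for some constant $C$;
\item[(ii)] for every $p$ and every $p$-test, $\phi(\theta,W)-\phi(\theta,Z)\to0$ in probability, where $Z\sim\GOE(n)$ is independent of $\theta$.
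\end{itemize}
We denote the class of these sequences by $\cU(\pi)$.
\end{definition}

The tests cover pairwise mean-field models with bounded vector spins at any temperature, with any number of replicas and any Lipschitz penalty on overlaps. At zero temperature they give the action convergence of Backhausz and Szegedy \cite{BS22}. Recording entropies as well parallels the large deviation convergence of sparse graphs \cite{BCG17}.

\subsection{Statement of main results}

An estimator is \emph{efficient} if it is a randomized algorithm that runs in time polynomial in $n$, with access to the binary digits of the entries of $Y$. Our assumption is the randomized form of the Satisfiability Hypothesis of Stearns and Hunt \cite{SH90}.

\begin{hypothesis}\label{hyp}
There is no $c>0$ for which a bounded-error randomized algorithm decides satisfiability of 3-CNF formulas with $N$ clauses in time $O(2^{N^{1-c}})$.
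\end{hypothesis}

We need only the case $c=0.02$. We do not assume the Exponential Time Hypothesis; see \cite{MIT26} for the current standing of the two hypotheses.

\begin{theorem}\label{thm:main}
Let $\pi$ have bounded support.
\begin{itemize}
\item[(a)] If $\E\Theta\ne0$, then $t$ steps of Bayes AMP have risk $\rho^2-q_{t+1}^2$ on every GOE-like sequence.
\item[(b)] If $\Psi$ has a unique minimizer, then the posterior mean of the Gaussian model has risk $\rho^2-\qB^2$ on every GOE-like sequence.
\item[(c)] Assume Hypothesis~\ref{hyp}. For every efficient estimator $\hat X$ there is a GOE-like sequence on which
\[
\Risk(\hat X)\ge\rho^2-\qA^2 .
\]
It can be chosen of the form $W=Z+\Delta+E$, where $Z\sim\GOE(n)$ is independent of $\theta$, $\Delta\succeq0$ has rank $n^{o(1)}$, and $\|E\|_{\op}\to0$ in probability.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Assume Hypothesis~\ref{hyp}. If $\Psi$ has a unique minimizer, and $\E\Theta\ne0$ or $\qA=0$, then
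\[
\inf_{\hat X}\ \sup_{\cU(\pi)}\Risk(\hat X)=\rho^2-\qB^2,\qquad
\inf_{\hat X\ \mathrm{efficient}}\ \sup_{\cU(\pi)}\Risk(\hat X)=\rho^2-\qA^2 .
\]
Moreover, for every bounded prior, every $\eps>0$ and every efficient $\hat\theta(Y)\in\RR^n\setminus\{0\}$, there is a GOE-like sequence with
\[
\liminf_{n\to\infty}\E\frac{\langle\hat\theta,\theta\rangle^2}{n\|\hat\theta\|^2}\le\qA+\eps,
\qquad\text{and hence}\qquad
\limsup_{n\to\infty}\frac1n\E\|\hat\theta-\theta\|^2\ge\rho-\qA-\eps .
\]
\end{corollary}

\begin{proof}
The first display combines Theorems~\ref{thm:earlier}(a) and~\ref{thm:main}. When $\qA=0$ the zero estimator attains the efficient risk. For the second display, pick a rational $q'\in(\qA,\qA+\eps]$ and apply Theorem~\ref{thm:main}(c) to $\hat X=q'n\hat\theta\hat\theta^{\sT}/\|\hat\theta\|^2$. Its risk is $\rho^2+q'^2-2q'\omega$, where $\omega$ is the limit inferior in the statement. Thus $\omega\le q'$.
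\end{proof}

\paragraph{The Gaussian conjecture.} Theorem~\ref{thm:main} does not prove that AMP is optimal for exactly Gaussian noise, and it does not imply Theorem~\ref{thm:earlier}(c). Our noise depends on the signal. It also differs from $Z$ along directions of vanishing density, which bounded spins cannot detect. The theorem does constrain any counterexample. Under Hypothesis~\ref{hyp}, an efficient estimator that surpasses AMP in the Gaussian model must lose its advantage under a perturbation of rank $n^{o(1)}$ and an error of vanishing norm, which together change no free energy.

\paragraph{Zero-mean prior.} If $\E\Theta=0$ and $\rho\le1$, then $\qA=0$. Efficient weak recovery over $\cU(\pi)$ is therefore impossible at and below the spectral threshold, although recovery is statistically possible whenever the minimizer $\qB$ is unique and positive. For $\E\Theta=0$ and $\rho>1$ the lower bound holds as stated, but we do not prove the matching upper bound. It would require a spectral initialization that is robust over $\cU(\pi)$.

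\paragraph{Semirandom models and worst-case hardness.} Adversarial changes to a planted model can move the statistical threshold \cite{MPW16} or separate algorithms \cite{dKNS20}, and AMP can be made robust to some of them \cite{IS26}. By part (b), our adversary has no statistical power at all. Worst-case hardness of finding sparse vectors has been studied in \cite{BBHKSZ12,CPR16,Bha26}. Those results give a gap in an objective value. An estimation problem needs more: a unique solution, with a prescribed law, surrounded by Gaussian behavior.

\paragraph{Sources of the method.} Hiding a planted vector in a subspace follows the spectral planting of \cite{BKW20}. The invisibility of Gaussian spikes is a second moment calculation as in \cite{MRZ15,PWBM18}. Requiring the queries of a proof system to mix goes back to Khot's quasi-random PCP \cite{Kho06}, and our local test is the Hadamard predicate of \cite{ST00}. Golowich \cite{Gol23} used low-rank matrices to build expanding families of subgroups. Our proof system uses Freivalds' check \cite{Fre77}, Bene\v s routing \cite{Ben65}, and the Ruzsa--Szemer\'edi construction \cite{RS78}.

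\section{Proof of Theorem \ref{thm:main}: Upper bounds}\label{sec:upper}

Fix a GOE-like sequence and work on the event $\|W\|_{\op}\le C$. In the functionals below, the coordinates $\theta$ and $x$ are clipped to $[-M,M]$. This makes them Lipschitz and does not change their values.

\subsection{Bayes AMP}

For any Lipschitz $\Phi$, the maximum of $\Phi(\hat\mu(\theta,X,WX))$ over $X\in[-M,M]^{n\times p}$ is the same for $W$ and for $Z$, up to $o(1)$ in probability. To see this, apply Definition~\ref{def:class} to $\beta\Phi$, with $\nu$ uniform on $[-M,M]^p$. Moving each entry of $X$ by at most $1/\beta$ changes $\beta\Phi$ by $O(1)$. Hence $\phi/\beta$ is within $O(\beta^{-1}\log\beta)$ of the maximum, and we let $\beta\to\infty$.

Take $X=(x^0,\dots,x^t)$, put $x^{-1}=0$, and let
\begin{align*}
-\Phi={}&\frac1n\|x^0-\E[\Theta]\mathbf 1\|_1+\frac1n\sum_{s<t}\big\|x^{s+1}-f_{s+1}(Yx^s-b_sx^{s-1})\big\|_1\\
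&+\Big|\frac{\langle\theta,x^t\rangle}n-q_{t+1}\Big|+\Big|\frac{\|x^t\|^2}n-q_{t+1}\Big| .
\end{align*}
Since $Yx^s=Wx^s+\theta\langle\theta,x^s\rangle/n$, this is a Lipschitz function of $\hat\mu(\theta,X,WX)$. By Theorem~\ref{thm:se} its maximum is $o(1)$ for $Z$, and hence for $W$. Take a maximizer for $W$. The residual vectors have bounded entries, so they are $o(\sqrt n)$ in Euclidean norm. As $\|Y\|_{\op}$ is bounded and the $f_s$ are Lipschitz, induction gives $\|x^s-m^s\|=o(\sqrt n)$. So $\langle\theta,m^t\rangle/n$ and $\|m^t\|^2/n$ tend to $q_{t+1}$ in probability, which proves (a). The same induction shows that finite precision changes the risk by an arbitrarily small amount.

\subsection{The posterior mean}

Let $\sG_Y(dx)\propto e^{H(x)}\pi^{\otimes n}(dx)$, where $H(x)=\frac12\langle x,Yx\rangle-\frac1{4n}\|x\|^4$. This is the posterior of the Gaussian model, and the estimator in (b) is $\sG_Y[xx^{\sT}]$. For independent samples $x,x'$ from $\sG_Y$, put $R_*=\langle x,\theta\rangle/n$ and $R_{12}=\langle x,x'\rangle/n$. The following lemma is proved in Appendix~\ref{app:overlap}.

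\begin{lemma}\label{lem:overlap}
In the Gaussian model, suppose $\Psi$ has a unique minimizer. For each $\eps>0$ there is $c>0$ such that $\E\,\sG_Y(|R^2-\qB^2|>\eps)\le e^{-cn}$ for large $n$, for both $R=R_*$ and $R=R_{12}$.
\end{lemma}

Choose a Lipschitz $g$ with values in $[0,c/2]$ that vanishes within distance $\eps$ of $\qB^2$ and equals $c/2$ beyond distance $2\eps$. In the Gaussian model $1\le\sG_Y[e^{ng(R^2)}]$ and $\E\,\sG_Y[e^{ng(R^2)}]\le2$. So $n^{-1}\log\sG_Y[e^{ng(R^2)}]\to0$ in probability.

This quantity is a difference of two free energies with $\nu=\pi\otimes\pi$. The only term that is not Lipschitz is $\langle x,Wx\rangle/n$. Clipping the entries of $Wx$ at level $B$ makes it Lipschitz and changes it by $O(1/B)$. Hence the convergence also holds for GOE-like noise, and by Markov's inequality $\sG_Y(|R^2-\qB^2|\ge2\eps)\to0$. The normalized squared error equals $\|\theta\|^4/n^2-2\sG_Y[R_*^2]+\sG_Y[R_{12}^2]$. It tends to $\rho^2-\qB^2$, which proves (b).

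\section{Proof of Theorem \ref{thm:main}: Lower bound}\label{sec:lower}

\subsection{Reduction to a subcritical spike}

The first lemma rewrites the Gaussian model as an explicit part plus a subcritical spike. It is proved in Appendix~\ref{app:types}.

\begin{lemma}\label{lem:types}
For every $\eta>0$ there are a finite set $\mathcal C$ of \emph{types}, a random pair $(\sfc,\sfx)\in\mathcal C\times\RR$ with finitely many values, a function $m:\mathcal C\to\RR$ and symmetric kernels $\kappa,\varpi:\mathcal C^2\to\RR$, all described by rational numbers, with the following properties.
\begin{itemize}
\item[(a)] $|m|,|\sfx|\le2M+2$, $\E[\sfx\mid\sfc]=0$ and $\E\,m(\sfc)^2\le\qA+\eta$. The conditional variance $v(\sfc)=\E[\sfx^2\mid\sfc]$ satisfies $\E\,v(\sfc)^2<1$.
\item[(b)] Let $(c_i,\xi_i)_{i\le n}$ be independent copies of $(\sfc,\sfx)$, and let $Z'\sim\GOE(n)$ be independent of them. Put
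\[
m=(m(c_i))_i,\qquad A=\big(\kappa(c_i,c_{i'})/n\big)_{i,i'},\qquad Q=I-\big(\varpi(c_i,c_{i'})/n\big)_{i,i'}.
\]
On an extended probability space there are independent $\theta\sim\pi^{\otimes n}$ and $Z\sim\GOE(n)$ such that, with probability tending to one, $\|Q\|_{\op}\le2$, $\|\theta-m-\xi\|\le\eta\sqrt n$ and
\[
\Big\|A+QZ'Q+\frac1n\xi\xi^{\sT}-\frac1n\theta\theta^{\sT}-Z\Big\|_{\op}\le\eta .
\]
\end{itemize}
\end{lemma}

The reduction will know $c$ and $Z'$. The vector $\xi$ will depend on a satisfying assignment.

\subsection{A subspace that encodes a formula}

Let $\varphi$ be a 3-CNF formula with exactly three literals per clause, repetitions allowed. By repeating a clause we may assume that it has $N=27^j$ literal occurrences.

Consider a family of subspaces $T$ of a finite $\FF_2$-vector space. Draw $T$ uniformly from the family, draw $a$ uniformly from $T$, and let $\mu$ be the law of $a$. For $f\in L^2(\mu)$, let $\hat f_T(\chi)=\E[f(a)\chi(a)\mid T]$ be the Fourier coefficients of $f|_T$, indexed by the characters $\chi$ of $T$. Norms and inner products of functions refer to $L^2(\mu)$.

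\begin{proposition}\label{prop:pcp}
There is a sequence $\eps_N\to0$ with the following property. For large $N$, in time $2^{O(N^{0.96})}$, one can construct from $\varphi$ a family of at most $2^{N^{0.96}}$ subspaces $T$, each of size at most $2^{N^{0.96}}$, and a rational basis of a subspace $V\subseteq L^2(\mu)$, such that:
\begin{itemize}
\item[(a)] For every $g\in L^2(\mu)$, $\ \E_T\big|\E[g(a)\mid T]-\E g(a)\big|\le\eps_N\|g\|$.
\item[(b)] If $\varphi$ is unsatisfiable, every $f\in V$ satisfies
\begin{equation}\label{eq:flat}
\E_T\max_\chi|\hat f_T(\chi)|\le\eps_N\|f\|.
\end{equation}
\item[(c)] If $\varphi$ has exactly one satisfying assignment, then $V$ contains a character $\chi_*$ of the ambient space, and \eqref{eq:flat} holds for every $f\in V_0:=V\cap\chi_*^\perp$.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{app:pcp}.

\subsection{From the subspace to a spiked matrix}

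Fix a large integer $L$. For $l\ge1$ put $B_l=2^{L4^l}$ and $k_l=B_l^6=2^{h_l}$. We draw a random linear functional $\cL$ as follows.
\begin{enumerate}
\item Draw a type $\sfc$, a uniform scale $l\in\{1,\dots,L\}$ and a uniform $T$, independently.
\item Draw a uniformly random linear map $a:\FF_2^{h_l}\to T$.
\item Draw independent variables $F(s)$, $s\in\FF_2^{h_l}$, each with the law of $\sfx$ given $\sfc$.
\end{enumerate}
For $f\in L^2(\mu)$ set
\[
\tilde f(s)=\frac1{k_l}\sum_{\omega\ne0}f(a(\omega))(-1)^{\omega\cdot s},\qquad \cL(f)=\sum_sF(s)\tilde f(s).
\]
Parseval's identity gives $\sum_s\tilde f(s)^2=k_l^{-1}\sum_{\omega\ne0}f(a(\omega))^2$. Hence
\begin{equation}\label{eq:second}
\E[\cL(f)^2\mid\sfc,l]\le v(\sfc)\|f\|^2 .
\end{equation}

Suppose that $\varphi$ is uniquely satisfiable. Then $\chi_*(a(\omega))=(-1)^{\omega\cdot s_*}$ for some $s_*$, so $\tilde\chi_*(s)=\mathbf 1_{s=s_*}-1/k_l$. Define $\xi=F(s_*)$. The pair $(\sfc,\xi)$ has the law of $(\sfc,\sfx)$ and is independent of $(l,T,a)$. Also $\E[\tilde w(s_*)\mid l]=(1-1/k_l)\langle w,\chi_*\rangle$. It follows that
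\begin{equation}\label{eq:honest}
\E(\cL(\chi_*)-\xi)^2\le1/k_1,\qquad \E[\cL(w)\mid\sfc,\xi]=0\quad\text{for }w\in V_0 .
\end{equation}
Thus $\chi_*$ produces the law we prescribed. The next lemma, proved in Appendix~\ref{app:clt}, says that all orthogonal directions produce Gaussians.

\begin{lemma}\label{lem:clt}
Given $p$ and $\delta>0$, the following holds for all large $L$, and then all large $N$. Let $w=(w_1,\dots,w_p)\in V_0^p$ have Gram matrix at most $I$. Then there are matrices $0\preceq\Sigma_l\preceq I$ and a random vector $\gamma$, with law $\mathcal N(0,v(\sfc)\Sigma_l)$ given $(\sfc,\xi,l)$, such that $\E|\cL(w)-\gamma|\le\delta$.
\end{lemma}

The covariance $\Sigma_l$ can be smaller than the Gram matrix, because mass may escape to rare large values. The random scale $l$ ensures that such mass rarely contributes values of order one.

Let $n=2^{\lceil N^{0.97}\rceil}$. Draw independent copies $\cL_1,\dots,\cL_n$, with types $c_i$ and scales $l_i$. Define $\Xi:V\to\RR^n$ by $\Xi f=(\cL_i(f))_{i\le n}$, and let $\Xi^*$ be its adjoint. Our instance is
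\begin{equation}\label{eq:instance}
Y=A+QZ'Q+\frac1n\,\Xi\Xi^* .
\end{equation}
It can be sampled from $\varphi$ in time polynomial in $n$, up to a rounding error of norm $o(1)$.

From now on, $o(1)$ and ``with high probability'' refer to $N\to\infty$ with $p,\eta,L$ fixed. They are uniform over formulas and over $p$-tests.

The tuple $(\sfc,l,T,a,F)$ takes $2^{O(N^{0.96})}=n^{o(1)}$ values. Every atom of $\mu$ has mass at least $2^{-2N^{0.96}}$, so $\dim V$ and the norm of $\cL$ are also $n^{o(1)}$. With high probability, the empirical law of the $n$ tuples is within total variation distance $n^{-1/3}$ of their true law. Let $\mathcal E$ be the event that this holds and $\|Q\|_{\op}\le2$. On $\mathcal E$, \eqref{eq:second} and $\E v<1$ give $\|\Xi\|_{\op}^2\le2n$.

\subsection{The instance has the Gaussian free energies}

Let $\varphi$ be uniquely satisfiable, and let $\xi\in\RR^n$ now denote the vector of the $n$ values $F(s_*)$. Write $U\in\RR^{n\times d}$ for the matrix of $\Xi|_{V_0}$ in an orthonormal basis, so that $d=n^{o(1)}$ and
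\[
\Xi\Xi^*=(\Xi\chi_*)(\Xi\chi_*)^{\sT}+UU^{\sT}.
\]
Put $\tilde\theta=m+\xi$ and $W^0=A+QZ'Q+(\xi\xi^{\sT}-\tilde\theta\tilde\theta^{\sT})/n$.

\begin{proposition}\label{prop:equiv}
Given $p$ and $\eta$, if $L$ is large enough then for every $p$-test, with high probability,
\[
\big|\phi(\tilde\theta,W^0+UU^{\sT}/n)-\phi(\tilde\theta,W^0)\big|\le\eta .
\]
\end{proposition}

\begin{proof}
We drop $\tilde\theta$ from the notation. Constants $C_p,c_p$ depend only on $p$ and $M$.

\emph{Lower bound.} The Gibbs measure on $X$ associated with $\phi(W^0)$ depends only on $(c,\xi,Z')$. Given these, the rows of $U$ are independent and centered, by \eqref{eq:honest}. By \eqref{eq:second}, the expected Gibbs average of $\|U^{\sT}X/n\|_F^2$ is at most $C_pd/n$. So with high probability, half of the Gibbs mass has $\|U^{\sT}X/n\|_F\le n^{-1/4}$. On $\mathcal E$, such $X$ satisfy $\|UU^{\sT}X/n\|_F=o(\sqrt n)$. Restricting the integral to them gives $\phi(W^0+UU^{\sT}/n)\ge\phi(W^0)-o(1)$.

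\emph{Upper bound: reduction to rank $p$.} Condition on the $n$ tuples and assume $\mathcal E$. For $\Gamma\in\RR^{n\times p}$ let
\[
\psi(\Gamma)=\E_{Z'}\,\phi(W^0+\Gamma\Gamma^{\sT}/n).
\]
By \eqref{eq:lip} and Gaussian concentration, the free energy deviates from $\psi(\Gamma)$ by more than $s$ with probability at most $2e^{-c_pns^2}$.

For each $X$ there is $O\in\RR^{d\times p}$ with $\|O\|_{\op}\le1$ and $OO^{\sT}U^{\sT}X=U^{\sT}X$. Take for its columns an orthonormal basis of the range of $U^{\sT}X$, padded with zeros. Then $UU^{\sT}X=(UO)(UO)^{\sT}X$. The set $\{\|O\|_{\op}\le1\}$ has a $(1/n)$-net of size $(3n)^{dp}=\exp(n^{o(1)})$. Split the integral over $X$ according to the nearest net point, and take a union bound. With high probability,
\[
\phi(W^0+UU^{\sT}/n)\le\sup_{\|O\|_{\op}\le1}\psi(UO)+o(1).
\]
It remains to show that $\psi(UO)\le\psi(0)+C_p\delta+o(1)$ uniformly in $O$, with $\delta$ as in Lemma~\ref{lem:clt}.

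\emph{Comparison with a Gaussian spike.} Fix $O$ and let $\Sigma_l$ be given by Lemma~\ref{lem:clt}. Let $\Gamma$ have independent rows $\gamma_i\sim\mathcal N(0,v(c_i)\Sigma_{l_i})$. Fix $\tau$ with $\E v^2<\tau<1$. Group the indices into finitely many classes according to $(c_i,\xi_i,l_i)$. With probability $1-o(1)$ over $\Gamma$, uniformly in the $\Sigma_l$:
\begin{itemize}
\item[(i)] after a permutation within classes, $n^{-1}\sum_i|(UO)_i-\gamma_i|\le2\delta$;
\item[(ii)] $\|\Gamma\|_F^2\le2pn$ and $\|Q\Gamma-\Gamma\|_F=o(\sqrt n)$;
\item[(iii)] $n^{-1}\sum_iv(c_i)\gamma_i\gamma_i^{\sT}\preceq\tau I$.
\end{itemize}
Items (ii) and (iii) follow from the law of large numbers. For (i), note that on $\mathcal E$ the rows of $UO$ in each class have empirical law within $\mathsf W_1$-distance $o(1)$ of their true law, for all $O$ at once. Now apply Lemma~\ref{lem:clt} and the law of large numbers for $\Gamma$.

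The function $\psi$ is invariant under permutations of rows within classes. For $\Gamma_1=UO$ we have
\[
(\Gamma_1\Gamma_1^{\sT}-\Gamma\Gamma^{\sT})X=(\Gamma_1-\Gamma)\,\Gamma_1^{\sT}X+\Gamma\,(\Gamma_1-\Gamma)^{\sT}X .
\]
Since $X$ is bounded, (i), (ii) and \eqref{eq:lip} give $|\psi(UO)-\psi(\Gamma)|\le C_p\delta$.

\emph{The Gaussian spike is invisible.} Condition $\Gamma$ on (iii), and let $\Lambda$ be the likelihood ratio of $Z'+\Gamma\Gamma^{\sT}/n$ with respect to $Z'$. Let $\Gamma'$ be an independent unconditioned copy of $\Gamma$, and let $J$ be a $p\times p$ standard Gaussian matrix. Then
\begin{align*}
\PP(\text{iii})\,\E\Lambda^2&\le\E\exp\Big(\frac{\|\Gamma^{\sT}\Gamma'\|_F^2}{2n}\Big)
=\E\exp\Big(\frac1{\sqrt n}\sum_i\gamma_i^{\sT}J\gamma_i'\Big)\\
&\le\E\exp\Big(\frac1{2n}\sum_iv(c_i)|J^{\sT}\gamma_i|^2\Big)\le\E e^{\tau\|J\|_F^2/2}=(1-\tau)^{-p^2/2}.
\end{align*}
So events of vanishing probability for $Z'$ have vanishing probability for $Z'+\Gamma\Gamma^{\sT}/n$. Hence
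\[
\phi(W^0+Q\Gamma\Gamma^{\sT}Q/n)=\psi(0)+o(1)
\]
with high probability over $(\Gamma,Z')$. By (ii) and concentration, the left side also equals $\psi(\Gamma)+o(1)$. Therefore some $\Gamma$ satisfying (i) and (ii) has $\psi(\Gamma)=\psi(0)+o(1)$. Finally $\psi(0)=\phi(W^0)+o(1)$ with high probability, and we choose $\delta$ small.
\end{proof}

\subsection{From an estimator to an algorithm for 3SAT}

In this subsection $C,c>0$ depend only on $M$. For each $p$, run the construction with $\eta=p^{-3}$ and with $L$ large enough for Proposition~\ref{prop:equiv} and for $k_1\ge2\eta^{-2}$. When $\varphi$ is uniquely satisfiable, draw $(\theta,Z)$ from its conditional law given $(c,\xi,Z')$ in Lemma~\ref{lem:types}. Let $Y$ be the rounded matrix \eqref{eq:instance}, and put $W=Y-\theta\theta^{\sT}/n$.

By \eqref{eq:honest}, $\|\Xi\chi_*-\xi\|\le\eta\sqrt n$ with high probability. Lemma~\ref{lem:types} then gives
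\[
\|W^0-Z\|_{\op}\le C\eta,\qquad\|W-Z-UU^{\sT}/n\|_{\op}\le C\eta .
\]
By \eqref{eq:lip} and Proposition~\ref{prop:equiv}, for each $p$-test, with high probability,
\begin{equation}\label{eq:close}
|\phi(\theta,W)-\phi(\theta,Z)|\le Cp^{-1/2}.
\end{equation}

Suppose that an efficient $\hat X$ has risk below $\mathsf r:=\rho^2-\qA^2$ on every GOE-like sequence of the form in (c). We may take $\hat X$ symmetric with entries in $[-M^2,M^2]$. We claim that there are arbitrarily large $p$ such that
\begin{equation}\label{eq:beats}
n^{-2}\,\E\|\hat X(Y)-\theta\theta^{\sT}\|_F^2\le\mathsf r-1/p
\end{equation}
for all large uniquely satisfiable formulas.

If not, then for every large $p$ we can pick a formula violating \eqref{eq:beats}. Pick these with increasing sizes, so large that each estimate above fails with probability at most $1/p$ and $d\le n^{1/p}$. Use the resulting pairs $(\theta,W)$ in their dimensions, and Gaussian noise in all other dimensions. Each test is a $p$-test for all large $p$, so by \eqref{eq:close} this sequence is GOE-like. It has the form in (c), with $\Delta=UU^{\sT}/n$, and its risk is at least $\mathsf r$. This contradiction proves the claim.

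Fix a large $p$ for which \eqref{eq:beats} holds. The data of Lemma~\ref{lem:types} and the integer $L$ are now constants. Put
\[
D=(\hat X(Y)-mm^{\sT})/n,\qquad D_*=(\theta\theta^{\sT}-mm^{\sT})/n .
\]
Then $\|D\|_F\le C$, and Lemma~\ref{lem:types} gives $\|D_*\|_F^2\ge\mathsf r-C\eta$ with high probability. By \eqref{eq:beats} and Markov's inequality, with probability at least $c/p$ we have $\|D-D_*\|_F^2\le\|D_*\|_F^2-1/(3p)$. On this event
\[
\frac1{6p}\le\langle D,D_*\rangle=\frac1n(\theta+m)^{\sT}D(\theta-m)\le\frac C{\sqrt n}\|D(\theta-m)\| .
\]
Since $\|\theta-m-\Xi\chi_*\|\le2\eta\sqrt n$, it follows that $\|D\,\Xi\chi_*\|\ge c\sqrt n/p$. The functions $u_i=\Xi^*De_i\in V$, $i\le n$, can be computed, and they satisfy
\[
\sum_i\langle u_i,\chi_*\rangle^2=\|D\,\Xi\chi_*\|^2,\qquad\sum_i\|u_i\|^2\le Cn .
\]
So for some constant $c_0>0$, some $u_i\ne0$ has $|\langle u_i,\chi_*\rangle|\ge(c_0/p)\|u_i\|$. By Jensen's inequality,
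\begin{equation}\label{eq:accept}
\E_T\max_\chi|(\hat u_i)_T(\chi)|\ge(c_0/p)\|u_i\| .
\end{equation}

Our algorithm accepts $\varphi$ if some nonzero $u_i$ satisfies \eqref{eq:accept}. It runs in time $2^{O(N^{0.97})}$ and accepts large uniquely satisfiable formulas with probability at least $c/p$. By Proposition~\ref{prop:pcp}(b), it never accepts a large unsatisfiable formula.

To treat an arbitrary formula with $N_0$ clauses, apply the isolation lemma \cite{VV86} with a random affine Toeplitz hash. This hash has circuits of size $N_0(\log N_0)^{O(1)}$ \cite{Sch77}. Introducing one variable per gate gives a 3-CNF formula of that size. It is unsatisfiable if the original is, and otherwise it is uniquely satisfiable with probability $\Omega(1/N_0)$. Repeating $O(N_0)$ times decides 3SAT in time $O(2^{N_0^{0.98}})$, contrary to Hypothesis~\ref{hyp}. This completes the proof of (c).\qed

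\appendix

\section{Proof of Lemma \ref{lem:overlap}}\label{app:overlap}

Write $q=\qB$. For $\lambda>0$ and a Lipschitz function $g\ge0$, let
\[
H_\lambda(x)=\frac{\sqrt\lambda}2\langle x,Zx\rangle+\frac{\lambda n}2R_*^2-\frac\lambda{4n}\|x\|^4,\qquad
\mathcal F_n^g(\lambda)=\frac1n\E\log\int e^{H_\lambda(x)-ng(R_*^2)}\pi^{\otimes n}(dx).
\]
By \cite{LM19} (see also \cite{EK18}), $\mathcal F_n^0(\lambda)$ converges to
\[
\mathcal F(\lambda)=\sup_{u\ge0}\Big\{\frac{\rho u}2-I(\Theta;\sqrt u\,\Theta+G)-\frac{u^2}{4\lambda}\Big\}.
\]
The maximizer at $\lambda=1$ is unique, so $\mathcal F'(1)=q^2/4$. Gaussian integration by parts gives
\begin{equation}\label{eq:deriv}
\frac d{d\lambda}\mathcal F_n^g(\lambda)=\E\,\sG^{g,\lambda}\Big[\frac12R_*^2-\frac14R_{12}^2\Big],
\end{equation}
where $\sG^{g,\lambda}$ is the Gibbs measure associated with $\mathcal F^g_n(\lambda)$.

By Bayes' rule, $R_*^2$ and $R_{12}^2$ have the same law $\zeta_n$ under $\E\,\sG_Y$. Suppose the lemma fails, so that $\zeta_n(|u-q^2|>\eps)=e^{-o(n)}$ along a subsequence. Pass to a further subsequence along which $n^{-1}\log\zeta_n(\mathcal J)$ converges in $[-\infty,0]$ for every rational open interval $\mathcal J$. Let $\mathcal K$ be the set of points $u$ such that the limit is zero for all $\mathcal J\ni u$. The set $\mathcal K$ is compact, and closed sets disjoint from it have exponentially small mass. So $\mathcal K$ contains a point other than $q^2$. Let $u=\max\mathcal K$ if this exceeds $q^2$, and otherwise let $u=\min\mathcal K<q^2$.

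Fix $\eta>0$. Let $g$ take values in $[0,1]$, vanish near $u$, and equal $1$ outside $(u-\eta,u+\eta)$. Then $\E\,\sG_Y[e^{-ng(R_*^2)}]=e^{-o(n)}$. The nonpositive variable $n^{-1}\log\sG_Y[e^{-ng(R_*^2)}]$ has exponentially small deviation probabilities, by Gaussian concentration in $Z$ and bounded differences in $\theta$. Its mean must therefore tend to zero. Thus $\mathcal F_n^g(1)\to\mathcal F(1)$, and $\sG^{g,1}\le e^{o(n)}\sG_Y$ with high probability.

Consequently, with high probability, $\sG^{g,1}$ gives exponentially small mass to the events $|R_*^2-u|\ge\eta$ and $\mathrm{dist}(R_{12}^2,\mathcal K)\ge\eta$. On $\|Z\|_{\op}\le3$ we have $\sup_x|H_\lambda-H_1|\le C|\lambda-1|n$ for $\lambda$ near $1$. So the same is true for $\sG^{g,\lambda}$ whenever $|\lambda-1|\le\delta$, for small enough $\delta$.

If $u=\max\mathcal K$, then \eqref{eq:deriv} is at least $u/4-\eta$ on this range, for large $n$. As $\mathcal F_n^g\le\mathcal F_n^0$, we obtain $\mathcal F(1+\delta)\ge\mathcal F(1)+\delta(u/4-\eta)$. Letting $\delta\to0$ and then $\eta\to0$ gives $q^2\ge u$, a contradiction. If $u=\min\mathcal K$, then \eqref{eq:deriv} is at most $u/4+\eta$. Hence $\mathcal F(1-\delta)\ge\mathcal F(1)-\delta(u/4+\eta)$, which gives $q^2\le u$, again a contradiction.\qed

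\section{Proof of Lemma \ref{lem:types}}\label{app:types}

Let $\delta>0$ be small compared with $\eta$.

\paragraph{Perturbing the prior.} For $\lambda<1$, the state evolution map of $\sqrt\lambda\,\Theta$ is $q\mapsto\lambda\SE(\lambda q)$. It is strictly below the diagonal at $q=\qA$ if $\qA>0$, and at all small $q>0$ if $\qA=0$. For fixed $q$, $\SE(q)$ is weakly continuous in the prior, among priors supported on $[-M-1,M+1]$.

Take $\lambda$ close to one and perturb the law of $\sqrt\lambda\,\Theta$. This gives a nonconstant variable $\Theta'$, with nonzero mean and finitely many values in $[-M-1,M+1]$, such that $\E(\Theta-\Theta')^2\le\delta^2$ and the AMP fixed point of $\Theta'$ is at most $\qA+\delta$. In the rest of this proof, $q_s,\sfy_s,\sfm_s$ and $\SE$ refer to $\Theta'$.

\paragraph{Conditioning on AMP.} Since $\SE'>0$ and $q_1>0$, the sequence $q_s$ is strictly increasing. At its limit $\SE'\le1$. Choose $t$ with $q_{t+1}-q_t\le\delta^2$ and $\SE'(q_t)\le1+\delta$.

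Run \eqref{eq:amp} on $Y^0=\theta^0(\theta^0)^{\sT}/n+Z$, where $\theta^0$ has independent entries distributed as $\Theta'$. Let $P$ be the projector onto the span of $m^0,\dots,m^{t-1}$, and let $P^\perp=I-P$. The data $(\theta^0,y^1,\dots,y^t)$ reveal $Z$ only through the adaptive queries $Zm^0,\dots,Zm^{t-1}$. By Gaussian conditioning \cite{Bol14,BM11}, we can write $P^\perp ZP^\perp=P^\perp Z'P^\perp$ with $Z'\sim\GOE(n)$ independent of these data. Thus
\begin{equation}\label{eq:cond}
Y^0=(Y^0P+PY^0-PY^0P)+P^\perp Z'P^\perp+\frac1n(P^\perp\theta^0)(P^\perp\theta^0)^{\sT}.
\end{equation}

Let $D$ have columns $m^0,\dots,m^{t-1},y^1,\dots,y^t$. By \eqref{eq:amp}, each $Y^0m^s$ with $s<t$ is a fixed combination of these columns. The Gram matrix of $\sfm_0,\dots,\sfm_{t-1}$ is $(q_{\min(s,s')+1})_{s,s'}$, which is invertible. So by Theorem~\ref{thm:se}, both $P$ and the first term of \eqref{eq:cond} have the form $D\Omega D^{\sT}/n+o(1)$ in operator norm, for fixed symmetric matrices $\Omega$. Also $\|P\theta^0-m^{t-1}\|=o(\sqrt n)$, since $\Theta'-\sfm_{t-1}$ is orthogonal to $\sfm_0,\dots,\sfm_{t-1}$.

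\paragraph{Rounding to types.} Partition $\RR^t$ into finitely many boxes, and let $\sfc$ be the box containing $(\sfy_1,\dots,\sfy_t)$. Put
\[
m(\sfc)=\E[\Theta'\mid\sfc],\qquad\sfx=(1-\delta)(\Theta'-m(\sfc)).
\]
Along a generating sequence of partitions, conditional expectations given $\sfc$ converge in $L^2$ to those given $(\sfy_1,\dots,\sfy_t)$. So for a fine partition $\E\,\Var(\Theta'\mid\sfc)^2\le1+2\delta$, and $\E v^2\le(1-\delta)^4(1+2\delta)<1$. Also $\E m(\sfc)^2\le q_{t+1}\le\qA+\delta$. This proves (a).

Let $c_i^0$ be the box containing $(y_i^1,\dots,y_i^t)$. In the two expressions $D\Omega D^{\sT}/n$, replace row $i$ of $D$ by the limiting conditional mean of a row of type $c^0_i$. This defines $\kappa$ and $\varpi$, and the error in operator norm is at most $\delta$ for a fine partition. Moreover $\E(\sfm_{t-1}-m(\sfc))^2\le4\delta^2$. So $P^\perp\theta^0$ is within $O(\delta\sqrt n)$ of the vector with entries $(1-\delta)(\theta^0_i-m(c_i^0))$.

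The pairs $(c_i^0,\theta_i^0)$ are exchangeable, and their empirical law converges to that of $(\sfc,\Theta')$. We can make them independent by changing $o(n)$ of the $c_i^0$. To do so, draw multinomial type counts within each level set of $\theta^0$, and alter a minimal, uniformly chosen set of entries to match them. This uses no information about $Z'$ and changes all the matrices by $o(1)$.

Finally draw $\theta_i$ given $\theta_i^0$ from the coupling of $(\Theta,\Theta')$, using fresh randomness. Then $\theta\sim\pi^{\otimes n}$ is independent of $Z$, and \eqref{eq:cond} gives (b). All the inequalities have slack, so a last small perturbation, with $m$ recomputed, makes the data rational.\qed

\section{Proof of Proposition \ref{prop:pcp}}\label{app:pcp}

Let $K=3^j$, so that $N=K^3$, and let $\FF$ be the field with $2^j$ elements. Throughout, $j$ is large.

\subsection{A proof checked by random linear combinations}

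\begin{lemma}\label{lem:linear}
In polynomial time one can construct from $\varphi$ an integer $\ell$, with $K\le\ell=O(j\,13.5^j)$, and a list of equations $P_\alpha(z,z',y,y')=0$ in $z,z'\in\FF^K$ and $y,y'\in\FF^\ell$, with these properties. For every $S\in\FF^{K\times\ell}$, each $P_\alpha(z,z',S^{\sT}z,S^{\sT}z')$ is a polynomial of degree at most two in $(z,z')$. The matrices $S$ for which all these polynomials vanish are in bijection with the satisfying assignments.
\end{lemma}

\begin{proof}
Identify $[K]$ with $\ZZ_3^j$. An \emph{array} is a function $[K]^3\to\FF$, and $\odot$ is the entrywise product. Index the literal occurrences by $[K]^3=\ZZ_3^{3j}$, so that the three occurrences in a clause differ only in the first digit. Let $\tau_b$ add one to digit $b$. Let $\varrho$ be a permutation whose cycles are the sets of occurrences of the variables. Let $X_+$ be the indicator of the positive literals. Satisfying assignments correspond bijectively to arrays $X$ such that, with $\bar X=X+X_+$,
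\begin{equation}\label{eq:sat}
X\odot X=X,\qquad X\circ\varrho=X,\qquad\bar X\odot(\bar X\circ\tau_1)\odot(\bar X\circ\tau_1^2)=0 .
\end{equation}

We rewrite \eqref{eq:sat} using auxiliary arrays, each determined by $X$, and two kinds of relations.
\begin{itemize}
\item[(L)] $\sum_\beta M_\beta X_\beta$ equals a known array. The linear maps $M_\beta$ all act as the identity on one common index out of the three.
\item[(M)] $X_3[b,\cdot,\cdot]$ is the matrix product $X_1[b,\cdot,\cdot]\,X_2[b,\cdot,\cdot]$ for every $b\in[K]$.
\end{itemize}
Constants, sums and compositions with $\tau_b$ are of type (L).

To express $X_3=X_1\odot X_2$, split $[K]^2$ into $\lceil1.5^j\rceil$ groups of size at most $6^j$. Label the elements of each group by distinct pairs $(x,e)\in\ZZ_3^j\times\{0,1\}^j$. For each group introduce arrays $X_1',X_2',X_3'$. If $(u,u')$ has label $(x,e)$, set
\[
X_1'[b,x,x+e]=X_1[b,u,u'],\qquad X_2'[b,x+e,x+2e]=X_2[b,u,u'],
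\]
and set all other entries of $X_1',X_2'$ to zero. Define $X_3'$ from $X_1',X_2'$ by (M). For $e,e_1,e_2\in\{0,1\}^j$, the equation $e_1+e_2=2e$ in $\ZZ_3^j$ forces $e_1=e_2=e$. Hence
\[
X_3'[b,x,x+2e]=X_1[b,u,u']\,X_2[b,u,u'].
\]
Filling in $X_1',X_2'$ and reading off $X_3$ are relations of type (L), acting as the identity on $b$. So one entrywise product costs $O(1.5^j)$ arrays.

Next, $\varrho$ is a product of $6j-1$ permutations that each alter a single digit, and these can be found in polynomial time. This is Bene\v s routing \cite{Ben65}, obtained by applying K\H onig's edge coloring theorem once per digit. If $\varrho'$ alters only digit $b$, then $X\circ\varrho'=\sum_{s\in\ZZ_3}I_s\odot(X\circ\tau_b^s)$ for known indicator arrays $I_s$. In total we use $O(j\,1.5^j)$ arrays.

For each array $X_\beta$ and each index $i\in\{1,2,3\}$, give $S$ a block of $K^2$ columns. This block is meant to be $X_\beta$ flattened with its $i$-th index as the row. Thus $\ell=O(j\,13.5^j)$, and $S^{\sT}z$ lists the claimed contractions $X_\beta^{(i)}(z)$ of $X_\beta$ with $z$ along index $i$. We impose three families of equations.
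\begin{itemize}
\item For $i\ne i'$, contracting $X_\beta^{(i)}(z)$ with $z'$ along index $i'$ equals contracting $X_\beta^{(i')}(z')$ with $z$ along index $i$.
\item Each relation (L) holds after contraction with $z$ along its common index.
\item Each relation (M) satisfies $\sum_uX_1^{(2)}(z)[b,u]\,X_2^{(3)}(z')[b,u]=\sum_uX_3^{(2)}(z)[b,u]\,z'_u$ for all $b$.
\end{itemize}
The first family holds identically if and only if the three blocks of each $X_\beta$ come from one array. Given this, the other two hold identically if and only if (L) and (M) do.
\end{proof}

\subsection{The subspaces and their mixing}

Let $r=\lceil\sqrt K\rceil$. The ambient space is $\FF^K\otimes\FF^\ell$, viewed over $\FF_2$. For $r$-dimensional $\FF$-subspaces $\sA\subseteq\FF^K$ and $\sB\subseteq\FF^\ell$, put
\[
T=\sA\otimes\FF^\ell+\FF^K\otimes\sB .
\]
Our family is indexed by all pairs $(\sA,\sB)$. The number of pairs and the size of $T$ are at most $2^{jr(K+\ell)}$. Here $jr(K+\ell)=O(j^2\,23.4^j)\le N^{0.96}$, because $27^{0.96}>23.6$.

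A \emph{label} of $T$ is an $\FF$-linear functional $\sigma$ on $T$. The characters of $T$ are the functions $\chi_\sigma=(-1)^{\mathrm{Tr}\,\sigma}$, where $\mathrm{Tr}:\FF\to\FF_2$ is the trace. A label assigns to each $z\in\sA$ the vector $y_z\in\FF^\ell$ representing $\sigma(z\otimes\cdot)$. Call $\sigma$ \emph{admissible} if $P_\alpha(z,z',y_z,y_{z'})=0$ for all $\alpha$ and all $z,z'\in\sA$. Define
\[
V=\{f\in L^2(\mu):\ \hat f_T(\chi_\sigma)=0\text{ for all $T$ and all inadmissible }\sigma\}.
\]
Linear algebra finds a basis of $V$ within the stated time. We regard a matrix $S$ as a functional on $\FF^K\otimes\FF^\ell$. If $\varphi$ has a unique satisfying assignment, let $S_*$ be its matrix from Lemma~\ref{lem:linear}. Every restriction of $S_*$ is admissible, so $\chi_*=(-1)^{\mathrm{Tr}\,S_*}$ lies in $V$.

\begin{lemma}\label{lem:swap}
The following two laws of $(T,T',a)$ are at total variation distance $O(2^{-j})$.
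\begin{itemize}
\item[(I)] Draw $a\sim\mu$, then draw $T,T'$ independently and uniformly among the members containing $a$.
\item[(II)] Draw $T,T'$ independently and uniformly, then draw $a$ uniformly from $T\cap T'$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a triple \emph{generic} if $\sA\cap\sA'=0$, $\sB\cap\sB'=0$, and $a\in T\cap T'$ has rank $2r$. The first two conditions give $T\cap T'=(\sA\otimes\sB')\oplus(\sA'\otimes\sB)$. The third says that both $r\times r$ blocks of $a$ are invertible. So the generic triples form a single orbit of $GL_K(\FF)\times GL_\ell(\FF)$. Both laws are invariant under this group, so it suffices to show that both give the orbit probability $1-O(2^{-j})$.

We use that a uniform matrix over $\FF$ has full rank with probability $1-O(2^{-j})$. This settles (II). It also shows that $a\sim\mu$ has rank $2r$ with probability $1-O(2^{-j})$. View such an $a$ as a map $(\FF^K)^*\to\FF^\ell$. Then $a\in T$ if and only if $a(\sA^\perp)\subseteq\sB$. By counting dimensions, this holds exactly when $\sA$ lies in the column space of $a$ and $\sB=a(\sA^\perp)$. In (I), therefore, $\sA$ and $\sA'$ are independent uniform $r$-dimensional subspaces of a space of dimension $2r$. They are complementary with probability $1-O(2^{-j})$, and in that case $\sB\cap\sB'=0$ too.
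\end{proof}

All members of the family have the same size, so $(T,a)$ in (I) has the law used to define $\mu$. To prove part (a), let $e_T$ be the sign of $\E[g\mid T]-\E g$, and put $\mathsf g(a)=\E[e_T\mid a]$. The quantity in (a) equals $\mathrm{Cov}(g,\mathsf g)$. By Lemma~\ref{lem:swap},
\[
\Var(\mathsf g)=\E_{\rm(I)}[e_Te_{T'}]-(\E e_T)^2=O(2^{-j}).
\]
The Cauchy--Schwarz inequality now gives (a).

\subsection{Soundness}

Assume that $\varphi$ has at most one satisfying assignment.

\begin{lemma}\label{lem:agree}
To some of the $T$ assign an admissible label $\sigma_T$, different from $S_*|_T$ if $S_*$ exists. For independent $T,T'$, the probability that both labels are defined and agree on $T\cap T'$ is $O(2^{-j/8})$.
\end{lemma}

\begin{proof}
We repeatedly use that a uniform $r$-dimensional subspace lies in a given hyperplane with probability at most $|\FF|^{-r}$. Call a labeled $T$ \emph{wrong} if $S_*$ does not exist, or if $\sigma_T\ne S_*$ on $\sA\otimes\FF^\ell$.

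Suppose neither $T$ nor $T'$ is wrong. Then $\sigma_T-S_*$ is nonzero on $\FF^K\otimes\sB$, and agreement forces it to vanish on $\sA'\otimes\sB$. This has probability at most $|\FF|^{-r}$ over $\sA'$. By symmetry it remains to bound
\[
\delta=\PP\big(T\text{ is wrong, $T'$ is labeled, and }\sigma_T=\sigma_{T'}\text{ on }\sA\otimes\sB'\big).
\]
Draw $T',T_0,T_1,\dots,T_{r+1}$ independently. Let $\mathcal A$ be the event that all $r+2$ pairs $(T_i,T')$ have this property. By Jensen's inequality, $\PP(\mathcal A)\ge\delta^{r+2}$.

By a union bound over hyperplanes, $\sA_1,\dots,\sA_{r+1}$ fail to span $\FF^K$ with probability at most $|\FF|^{K-r(r+1)}\le|\FF|^{-r}$. If they span and are labeled, choose a basis of $\FF^K$ from their union. Define $S$ by $S(z\otimes\cdot)=\sigma_{T_i}(z\otimes\cdot)$ for each basis vector $z$, where $\sA_i$ is the subspace from which $z$ was chosen. This $S$ depends only on $T_1,\dots,T_{r+1}$. On $\mathcal A$ we have $\sigma_{T'}=S$ on $\FF^K\otimes\sB'$, and hence $\sigma_{T_0}=S$ on $\sA_0\otimes\sB'$. There are two cases.
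\begin{itemize}
\item $\sigma_{T_0}\ne S$ on $\sA_0\otimes\FF^\ell$. Then agreement on $\sA_0\otimes\sB'$ has probability at most $|\FF|^{-r}$ over $\sB'$.
\item $\sigma_{T_0}=S$ on $\sA_0\otimes\FF^\ell$. As $T_0$ is wrong, $S$ does not encode a satisfying assignment. So some polynomial of Lemma~\ref{lem:linear} is nonzero. As $\sigma_{T_0}$ is admissible, this polynomial vanishes on $\sA_0\times\sA_0$. We can generate $\sA_0$ so that it contains $r$ independent uniform vectors. By the Schwartz--Zippel lemma, this case has probability at most $(2/|\FF|)^{\lfloor r/2\rfloor}\le|\FF|^{-r/4}$.
\end{itemize}
Therefore $\delta^{r+2}\le3|\FF|^{-r/4}$, and $\delta\le3|\FF|^{-1/8}$.
\end{proof}

Let $f\in V$. For each $T$, let $\sigma_T$ maximize $|\hat f_T(\chi_\sigma)|$ over the admissible labels other than $S_*|_T$. Let $e_T$ be the sign of that coefficient, with $e_T=0$ if there is no such label. Put $\mathsf g(a)=\E[e_T\chi_{\sigma_T}(a)\mid a]$. Then
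\[
\E_T\big[e_T\hat f_T(\chi_{\sigma_T})\big]=\langle f,\mathsf g\rangle,\qquad
\|\mathsf g\|^2=\E_{\rm(I)}\big[e_Te_{T'}\chi_{\sigma_T}(a)\chi_{\sigma_{T'}}(a)\big].
\]
Under (II), the average over $a$ vanishes unless the two labels agree on $T\cap T'$. So Lemmas~\ref{lem:swap} and~\ref{lem:agree} give $\|\mathsf g\|^2=O(2^{-j/8})$. The coefficients of inadmissible labels are zero, so this proves (b) with $\eps_N=O(2^{-j/16})$.

For (c), the one remaining coefficient is $\E[f\chi_*\mid T]$. If $f\perp\chi_*$, its mean absolute value is $O(2^{-j/2})\|f\|$ by the proof of (a).\qed

\section{Proof of Lemma \ref{lem:clt}}\label{app:clt}

Regard $w$ as an $\RR^p$-valued function, with $\E_\mu|w|^2\le p$. Constants $C$ depend only on $p$ and $M$. Given $l$, write $w=w^{\rm lo}+w^{\rm mid}+w^{\rm hi}$ according to whether $|w|$ lies in $[0,B_l]$, $(B_l,B_{l+1}]$ or $(B_{l+1},\infty)$. Put $\Sigma_l=\E_\mu[w^{\rm lo}(w^{\rm lo})^{\sT}]\preceq I$.

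The middle ranges are disjoint for different $l$. Since $l$ is uniform, \eqref{eq:second} gives $\E|\cL(w^{\rm mid})|^2\le C/L$. The vector $\cL(w^{\rm hi})$ is nonzero with probability at most $k_l\,p/B_{l+1}^2=p/B_l^2$. By \eqref{eq:second} and Cauchy--Schwarz, $\E|\cL(w^{\rm hi})|\le C/B_1$. It remains to treat $w^{\rm lo}$. Fix $l$, and write $B=B_l$ and $k=B^6$.

\paragraph{The covariance concentrates.} By Parseval's identity,
\[
\tilde\Sigma:=\sum_s\tilde w^{\rm lo}(s)\tilde w^{\rm lo}(s)^{\sT}=\frac1k\sum_{\omega\ne0}w^{\rm lo}(a(\omega))\,w^{\rm lo}(a(\omega))^{\sT}.
\]
Given $T$, the points $a(\omega)$ with $\omega\ne0$ are pairwise independent and uniform in $T$. Together with Proposition~\ref{prop:pcp}(a), this gives
\begin{equation}\label{eq:cov}
\E\|\tilde\Sigma-\Sigma_l\|_F\le C\big(B^2/\sqrt k+B^2\eps_N\big)=C/B+o(1).
\end{equation}

\paragraph{No coefficient is large.} Let $g$ be the $i$-th coordinate of $w^{\rm lo}$. Then $\E_\mu|w_i-g|\le p/B$. Applying \eqref{eq:flat} to $w_i$ gives
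\[
\E_T\max_\chi|\hat g_T(\chi)|\le\eps_N+p/B .
\]
Next,
\[
\sum_s\tilde g(s)^4=k^{-3}\sum_{\substack{\omega_1+\dots+\omega_4=0\\ \omega_1,\dots,\omega_4\ne0}}\ \prod_{u=1}^4g(a(\omega_u)).
\]
If $\omega_1,\omega_2,\omega_3$ are linearly independent, the product has conditional mean $\sum_\chi\hat g_T(\chi)^4$ given $T$. At most a fraction $7/k$ of all triples are dependent. Hence
\[
\E\Big[\sum_s\tilde g(s)^4\,\Big|\,T\Big]\le\max_\chi|\hat g_T(\chi)|^2\;\E[g^2\mid T]+7B^4/k .
\]
Take fourth roots and use H\"older's inequality with $\|g\|\le1$. Summing over coordinates gives
\begin{equation}\label{eq:max}
\E\max_s|\tilde w^{\rm lo}(s)|\le CB^{-1/2}+o(1).
\end{equation}

\paragraph{Conclusion.} Condition on $(\sfc,l,T,a,\xi)$. Then
\[
\cL(w^{\rm lo})=\xi\,\tilde w^{\rm lo}(s_*)+\sum_{s\ne s_*}F(s)\,\tilde w^{\rm lo}(s),
\]
where the $F(s)$ are independent, centered and bounded by $2M+2$, with variance $v(\sfc)$. By the Lindeberg central limit theorem and the bound on second moments, there is $\delta'>0$ with the following property. If $\max_s|\tilde w^{\rm lo}(s)|\le\delta'$ and $\|\tilde\Sigma-\Sigma_l\|_F\le\delta'$, then this conditional law is within $\mathsf W_1$-distance $\delta/2$ of $\mathcal N(0,v(\sfc)\Sigma_l)$.

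By \eqref{eq:cov} and \eqref{eq:max}, the exceptional event has arbitrarily small probability once $L$, and then $N$, is large. By \eqref{eq:second} and Cauchy--Schwarz, its contribution to the expected distance is also arbitrarily small. Taking $\gamma$ from the optimal conditional coupling proves the lemma.\qed

\end{document}
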